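\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\Map}{\mathsf{Map}}
\newcommand{\Fun}{\mathsf{Fun}}
\newcommand{\Hom}{\mathsf{Hom}}
\newcommand{\Tang}{\mathsf{Tang}}
\newcommand{\Bord}{\mathsf{Bord}}
\newcommand{\Sq}{\mathsf{Sq}}
\newcommand{\Glob}{\mathsf{Glob}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\obj}{\mathsf{obj}}
\newcommand{\kEnd}{k\mathsf{End}}
\newcommand{\fr}{\mathsf{fr}}
\newcommand{\co}{\mathsf{co}}
\newcommand{\reg}{\mathsf{reg}}
\newcommand{\off}{\mathsf{off}}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
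\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fX}{\mathfrak X}
\newcommand{\uno}{\mathbf 1}
\newcommand{\wT}{\widetilde T}

\begin{document}

\title{The tangle hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the tangle hypothesis of Baez--Dolan and Lurie in every dimension and codimension, with arbitrary tangential structure, and deduce the cobordism hypothesis. The proof assumes no conjecture about factorization homology and uses no Morse theory.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, we prove the tangle hypothesis, and with it the cobordism hypothesis. Ayala \& Francis \cite{AF1} derived both from a conjecture about factorization homology with adjoints. Here that assumption is removed.

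They liken the cobordism hypothesis to the uniqueness theorem of Eilenberg--Steenrod, and handle decompositions to cellular homology. In this comparison, our argument corresponds to singular homology:

\begin{center}
\begin{tabular}{|l|l|}
\hline
{\bf Homology} & {\bf Tangles}\\ \hline
Singular simplices & Grids of hyperplanes transverse to a tangle\\ \hline
Small simplices; Mayer--Vietoris & Small grids; descent\\ \hline
Homotopy invariance & Invariance under stratumwise equivalences\\ \hline
The value on a point & The value on a linear tangle\\ \hline
\end{tabular}
\end{center}

Both hypotheses were posed by Baez \& Dolan \cite{BD}. Lurie \cite{Lu1} gave them their $\infty$-categorical form and outlined proofs, based on handle decompositions and the theory of framed functions (see \cite{EM}). For the cobordism hypothesis, Harpaz \cite{Ha} proved the case of dimension 1, Schommer-Pries \cite{SP1} proved a bicategorical form in dimension 2, and a preprint of Grady \& Pavlov \cite{GP2} treats all dimensions, with geometric structures. For the tangle hypothesis, Ayala \& Francis \cite{AF2} proved the case of dimension 1 in all codimensions. We know of no earlier complete proof of the $\infty$-categorical tangle hypothesis in dimension $n\geq 2$. The conjecture assumed in \cite{AF1} appears to remain open; by the erratum to \cite{AFR}, its analogue without adjoints need not hold in dimensions above 2.

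Our main results are the following.

\begin{theorem}[Cobordism hypothesis]\label{thm.bord}
Let $\fX$ be a symmetric monoidal $(\infty,n)$-category with duals and adjoints. Evaluation at the point is an equivalence
\[
\Map^{\otimes}(\Bord_n^{\fr},\fX)\xrightarrow{\ \simeq\ }\obj(\fX).
\]
Further, $\mathsf O(n)$ acts on $\obj(\fX)$, and for a tangential structure $\theta\colon B\to\mathsf{BO}(n)$ with fiber $F$ there is an equivalence $\Map^\otimes(\Bord_n^\theta,\fX)\simeq\Map^{\mathsf O(n)}(F,\obj(\fX))$.
\end{theorem}

As in \cite{AF1}, this is obtained from the tangle hypothesis by letting the codimension grow.

\begin{theorem}[Tangle hypothesis]\label{thm.tang}
Let $n\geq0$ and $k\geq1$, and let $\uno\in\cC$ be a pointed $(\infty,n+k)$-category with adjoints. Evaluation at the tangle $\{0\}\subset\RR^k$ is an equivalence
\[
\Map_\ast(\Tang^{\fr}_{n\subset n+k},\cC)\xrightarrow{\ \simeq\ }\kEnd_\cC(\uno).
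\]
Further, there is a local system $\cE_\cC$ on $\Gr_n(\RR^{n+k})$, with fiber $\kEnd_\cC(\uno)$, such that
\[
\Map_\ast(\Tang^{\theta}_{n\subset n+k},\cC)\ \simeq\ \Gamma(B;\theta^\ast\cE_\cC)
\]
naturally in the tangential structure $\theta\colon B\to\Gr_n(\RR^{n+k})$.
\end{theorem}

The tangle categories themselves have adjoints (Proposition~\ref{prop.glob}). So the univalent completion of $\Tang^{\fr}_{n\subset n+k}$ is the free pointed $(\infty,n+k)$-category with adjoints on a $k$-endomorphism.

The proof is an induction on the ambient dimension $N=n+k$. It rests on the following observation.
\begin{itemize}
\item[~] Locally, a tangle is a graph. Fixing the cuts in one normal direction leaves a normal crossing stratification of $\RR^{N-1}$, in which the critical points of that coordinate are not marked, since they lie between the cuts.
\end{itemize}
We therefore prove an invariance theorem for all normal crossing stratifications (Theorem~\ref{thm.inv}). To make arbitrary transverse cuts available, we replace $\cC$ by its multiple category of lax cubes. Adjoints enter the induction at one point only, where a line in a plane is tilted.

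Cutting along transverse hyperplanes is the method by which classifying spaces of bordism categories were computed in \cite{GMTW}, \cite{BM}, and \cite{SP2}. Grady \& Pavlov \cite{GP1} used subdivision to prove that extended field theories are local. Our \S\ref{sec.descent} is of the same kind. The theory of companions is due to Grandis--Par\'e \cite{GrP} and Shulman \cite{Sh}, and for $\infty$-categories to Ruit \cite{Ru}, Loubaton \cite{Lo}, and Loubaton--Ruit \cite{LR}. The results we quote about companions and Gray products, some of them from recent preprints, are stated in \S\ref{sec.squares}.

We use the multisimplicial model of tangles and bordisms, as in \cite{Lu1}, \cite{CS}, \cite{SP2}, and \cite{CHS}. Its morphisms are the same framed tangles as in \cite{AF1}, but we do not construct a comparison with the stratified model used there. We make no claim about the conjecture of \cite{AF1} itself.

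\subsection{Notation}
\begin{itemize}
\item An $(\infty,N)$-category \emph{has adjoints} if its $j$-morphisms have left and right adjoints for $0<j<N$.
\item $\kEnd_\cC(\uno)$ is the space of $k$-endomorphisms of the object $\uno$.
\item $\cC_{\leq j}$ is the maximal $(\infty,j)$-subcategory, and $\obj(\cC)=\cC_{\leq0}$.
\item $\cA^{\co}$ is the $(\infty,2)$-category $\cA$ with its 2-morphisms reversed.
\item $\Gamma(S;\cL)$ is the space of sections of a local system of spaces $\cL$ on $S$.
\item $\fB^k$ and $\Omega^k$ are $k$-fold delooping and looping of higher categories.
\end{itemize}

\section{Preliminaries}

In this section, we replace a higher category with adjoints by a multisimplicial space in which all directions play the same role.

\subsection{Multisimplicial spaces}

An \emph{$N$-uple space} is a presheaf of spaces on $\mathbf\Delta^N$. Multisimplicial topological spaces are regarded as such through their weak homotopy types, and limits and colimits are homotopical. A \emph{slice} is obtained by fixing the indices in some of the directions. An $N$-uple space is \emph{Segal} if its one-variable slices are Segal spaces. A map is a \emph{Segal equivalence} if $\Map(-,D)$ inverts it for every Segal $D$.

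We call $X$ \emph{globular} if, for each pair $i<j$, the slice $p_i=0$ is constant in $p_j$. The globular Segal objects are the $N$-fold Segal spaces, or flagged $(\infty,N)$-categories, and the complete ones among them are the $(\infty,N)$-categories.

For a double space $X$, call the first direction horizontal and the second vertical, and put
\[
HX(p,q):=X(p,q)\times_{X(0,q)^{p+1}}X(0,0)^{p+1}.
\]
Let $H_{ij}$ be this operation applied in directions $i<j$ of an $N$-uple space. It is right adjoint to the inclusion of the objects satisfying the globularity condition for $(i,j)$, and it preserves Segal objects. If the conditions hold for all pairs lexicographically preceding $(i,j)$, they continue to hold after applying $H_{ij}$. So applying all $H_{ij}$ in lexicographic order gives the right adjoint $\Glob$ to the inclusion of globular objects.

We will use the following form of the Seifert--van Kampen theorem \cite[Theorem A.3.1]{Lu2}. Let a poset index open subsets $U_\pi$ of a topological space $T$ monotonically. If $\{\pi\mid t\in U_\pi\}$ is weakly contractible for each $t\in T$, then $\colim U_\pi\simeq T$.

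\subsection{Squares and companions}\label{sec.squares}

We quote three results.

First, $(\infty,\infty)$-categories carry a biclosed monoidal structure, the Gray product $\otimes$; see \cite{Ca} and \cite[\S1]{Lo}. The product $[p]\otimes[q]$ is the usual strict 2-category presented by a grid of lax squares. We order the factors so that collapsing each $\{a\}\otimes A\subset[p]\otimes A$ to a point yields, naturally in $[p]$ and $A$, the category $[p;A]$ with objects $0,\dots,p$ and $\Hom(a,b)=A^{b-a}$ for $a\leq b$.

The second result concerns the two internal homs $\Fun^{\sf lax}$ and $\Fun^{\sf oplax}$.

\begin{theorem}[{\cite[\S3.5]{He}}; see also {\cite[\S7]{JFS}} and \cite{Ma}]\label{thm.lax}
If the $j$-morphisms of $\cC$ have both adjoints for $1\leq j\leq r$, then those of $\Fun^{\sf lax}([p],\cC)$ and $\Fun^{\sf oplax}([p],\cC)$ have both adjoints for $1\leq j\leq r-1$.
\end{theorem}

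We recall how this is assembled. Having adjoints is preserved by limits, so one may take $p=1$. By \cite[Proposition 3.5.1]{He}, a lax square has both adjoints once the 1- and 2-morphisms of $\cC$ do. The hom category between arrows $a\to b$ and $c\to d$ is the pullback of the (op)lax arrow category of $\Hom(a,d)$ along its two projections to $\Hom(a,c)\times\Hom(b,d)$. Induction on $r$ handles the higher morphisms.

For the third result, recall that a \emph{companion} of a vertical arrow $v\colon a\to b$ in a double Segal space is a horizontal arrow $h\colon a\to b$ together with two squares. One has $v$ and $h$ as its target edges, the other has them as its source edges, and their remaining edges are identities. Their vertical and horizontal composites are required to be homotopic to the identity squares of $v$ and $h$. A \emph{conjoint} is a companion after reversing one direction. The companion and conjoint of a vertical arrow are adjoint in $HX$ (\cite{GrP}, \cite{Sh}, \cite{Ru}).

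Given a functor $\cV\to\cB$ from an $(\infty,1)$-category to an $(\infty,2)$-category, let $\Sq(\cV\to\cB)(p,q)$ be the space of functors $[p]\otimes[q]\to\cB$ with lifts to $\cV$ of the columns $\{a\}\otimes[q]$. Write $\Sq(\cA):=\Sq(\cA_{\leq1}\to\cA)$, so that $H\Sq(\cA)=\cA$.

\begin{theorem}[{\cite{Lo}, first theorem of the introduction, $n=1$}; see also \cite{LR}]\label{thm.eff}
The functor $\Sq$ is an equivalence from essentially surjective functors $\cV\to\cB$ to double Segal spaces $X$ in which each $X(p,\bullet)$ is complete and each vertical arrow has a companion.
\end{theorem}

\begin{lemma}\label{lem.comp}
Let $X$ be a double Segal space in which each vertical arrow has a companion. For each $(\infty,2)$-category $\cA$, the restriction $\Map(X,\Sq\cA)\to\Map(HX,\Sq\cA)$ is an equivalence.
\end{lemma}

\begin{proof}
The target is $\Map(HX,\cA)$. Suppose first that each $X_p:=X(p,\bullet)$ is complete. Then $X\simeq\Sq(\cV\to\cB)$, and $\Map(X,\Sq\cA)\simeq\Map(\cB,\cA)$ by Theorem~\ref{thm.eff}. The map $HX\to\cB$ is fully faithful and essentially surjective, which proves this case.

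In general, let $\widehat X_p$ be the completion of $X_p$. Then $\Map(\widehat X,\Sq\cA)\simeq\Map(X,\Sq\cA)$. Composing a horizontal arrow with companions shows that vertical isomorphisms lift along $X_1\to X_0\times X_0$, and hence along $X_p\to X_0^{p+1}$. Completion preserves pullbacks along such maps: the comparison map is always fully faithful, and the lifting property makes it essentially surjective. Therefore $\widehat X$ is Segal and has companions. Moreover, the completion of $(HX)_p$ is $\widehat X_p\times_{\widehat X_0^{p+1}}X(0,0)^{p+1}$. So $HX\to H\widehat X$ becomes an equivalence on completing, and the first case applies.
\end{proof}

\begin{lemma}\label{lem.sym}
Let $\cA$ be an $(\infty,2)$-category with adjoints. Transposing the two directions carries $\Sq(\cA)$ to $\Sq(\cA^{\co})$, and so does reversing the vertical direction. Both equivalences are natural in $\cA$.
\end{lemma}

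\begin{proof}
The first assertion is the isomorphism $[q]\otimes[p]\cong([p]\otimes[q])^{\co}$.

Let $R$ be the vertical reversal of $\Sq(\cA)$, so that $HR=\cA^{\co}$. A companion in $R$ is an adjoint in $\cA$. Theorem~\ref{thm.eff} thus gives a natural equivalence $R\simeq\Sq(\cV\to\cA^{\co})$, where $\cV$ has the same space of objects as $\cA$.

Consider the space of squares in $R$ that exhibit their source edges as companions. In $\Sq(\cV\to\cA^{\co})$, this is the graph of the map from arrows of $\cV$ to arrows of $\cA$. In terms of $\cA$, it is the space of units (or of counits) of adjunctions. That space projects by an equivalence to each of the two adjoints, since adjoints exist and are unique \cite{RV}. Hence $\cV\to\cA_{\leq1}$ is an equivalence.
\end{proof}

\subsection{Rigid multisimplicial spaces}

\begin{definition}
A Segal $N$-uple space is \emph{rigid} if each of its two-variable slices is of the form $\Sq(\cA)$ for an $(\infty,2)$-category $\cA$ with adjoints. A map is a \emph{rigid equivalence} if $\Map(-,D)$ inverts it for every rigid $D$.
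\end{definition}

\begin{observation}\label{obs.rigid}
\begin{enumerate}
\item Rigid equivalences include Segal equivalences. They satisfy two-out-of-three and are closed under colimits and cobase change. By Lemma~\ref{lem.sym}, they are preserved by permuting and reversing directions.
\item Choose a set of directions. If a map is a rigid equivalence on each slice obtained by fixing the indices $p$ in those directions, then it is a rigid equivalence. Indeed, $\Map(X,D)$ is a limit of the spaces $\Map(X_p,D_q)$, and each $D_q$ is rigid. The same holds for Segal equivalences.
\item Let $Q=\Sq([1])$, so that $Q(p,q)$ is the set of monotone maps $[p]\times[q]\to[1]$. Then $HQ$ is $\Delta^1$, placed horizontally. By Lemma~\ref{lem.comp}, $\Delta^1\to Q$ is a rigid equivalence. So is its vertical reversal.
\end{enumerate}
\end{observation}

\begin{prop}\label{prop.cubes}
Let $\cC$ be an $(\infty,N)$-category with adjoints. The $N$-uple space
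\[
\Sq^N(\cC)(p):=\Map([p_1]\otimes\dots\otimes[p_N],\cC)
\]
is rigid, and $\Glob\,\Sq^N(\cC)\simeq\cC$.
\end{prop}

\begin{proof}
Write $D=\Sq^N(\cC)$. It is Segal because $\otimes$ preserves colimits in each variable.

Its slices in adjacent directions $(i,i+1)$ are $\Sq(\cA)$, naturally in the other indices. Here $\cA$ is the maximal $(\infty,2)$-subcategory of the result of applying $N-2$ internal homs to $\cC$. By Theorem~\ref{thm.lax}, $\cA$ has adjoints.

By the naturality in Lemma~\ref{lem.sym}, $D$ is therefore equivalent to the $N$-uple space obtained from it by exchanging two adjacent directions and reversing one of them. So, for $i<j-1$, each $(i,j)$-slice of $D$ is an $(i,j-1)$-slice, up to reversing a direction. Induction on $j-i$ shows that $D$ is rigid.

Applying $H_{12},\dots,H_{1N}$ to $D$ gives $p\mapsto\Map([p_1;[p_2]\otimes\dots\otimes[p_N]],\cC)$. The remaining operations are iterated pullbacks, and $[p_1;-]$ preserves pushouts. Continuing, we arrive at $p\mapsto\Map([p_1;[p_2;\dots[p_N]]],\cC)$, which is the $N$-fold Segal space of $\cC$.
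\end{proof}

\section{Homotopy invariance}

In this section, we associate an $N$-uple space $\cG(P)$ to a family $P$ of normal crossing stratifications of open subsets of $\RR^N$. We show that, up to rigid equivalence, it is a homotopy invariant of the strata. The steps are these.
\begin{enumerate}
\item In Proposition~\ref{prop.descent}, we show that $\cG$ satisfies descent.
\item In Proposition~\ref{prop.graph}, we compute $\cG$ for translates of a fixed stratification along a graph.
\item In Proposition~\ref{prop.local}, we reduce a neighborhood of a deepest stratum to that case.
\end{enumerate}

\subsection{Patterns and grids}

Let $E$ be any topological space. A function on an open subset of $E\times\RR^N$ is \emph{smooth} if its partial derivatives of all orders in the $\RR^N$ directions exist and are continuous. Differentials, and the word submersion, always refer to those directions.

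A \emph{face} of $\RR^m$ is a subset on which each coordinate has a prescribed sign in $\{-,0,+\}$. A \emph{model} is a closed subset $Z\subset\RR^m$ that is a union of faces. Write $\nu(z)$ for the number of vanishing coordinates of $z$. Put $d_Z(z)=\nu(z)$ for $z\in Z$, and $d_Z(z)=0$ otherwise.

\begin{definition}
A \emph{pattern} on $\RR^N$ is a space $E$, an open subset $P\subset E\times\RR^N$, and a \emph{depth} function $d$ on $P$ that is locally of the form $d_Z\circ f$, for a model $Z\subset\RR^m$ and a submersion $f$ to $\RR^m$. Its \emph{strata} are the sets $S_j=d^{-1}(j)$. A \emph{map of patterns} $P'\to P$ is a continuous map $E'\to E$ that carries $P'$ into $P$ and preserves depth.
\end{definition}

The stratum $S_0$ is open. Near a point of depth $m>0$, we can take $f$ with values in $\RR^m$ and vanishing at that point; then $S_m=\{f=0\}$ locally. For each $e\in E$, the fiber of $S_j$ over $e$ is a submanifold of $\RR^N$ of codimension $j$.

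A \emph{grid} $g$ of shape $p\in\mathbf\Delta^N$ consists of \emph{cuts} $c^i_0\leq\dots\leq c^i_{p_i}$ in $\RR$, for $1\leq i\leq N$. Its \emph{box} is $|g|=\prod_i[c^i_0,c^i_{p_i}]$. For $w\in|g|$, let $I_g(w)$ be the set of those $i$ for which $w_i$ is a cut in direction $i$.

\begin{definition}
The grid $g$ is \emph{transverse} to $e\in E$ if $\{e\}\times|g|\subset P$ and, at each $w\in|g|$, the coordinates indexed by $I_g(w)$ restrict to a submersion on the stratum through $(e,w)$. The $N$-uple space $\cG(P)$ assigns to $p$ the space of pairs $(e,g)$ with $g$ of shape $p$ and transverse to $e$. The simplicial operators delete and repeat cuts.
\end{definition}

Transversality is an open condition on $(e,g)$. Indeed, suppose it holds at a point $w$ of positive depth, and choose $f$ vanishing there as above. Then $f$ and the coordinates $w_I$, for $I=I_g(w)$, form a submersion near $(e,w)$. This gives transversality to all nearby strata, and boxes are compact.

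If $d=0$, shrinking each grid to its first corner shows that $\cG(P)$ is equivalent to the constant $N$-uple space $P$.

\subsection{Descent}\label{sec.descent}

For $\lambda>0$, let $\cG^\lambda(P)\subset\cG(P)$ consist of the grids whose boxes have all sides shorter than $\lambda$.

\begin{lemma}\label{lem.small}
The inclusion $\cG^\lambda(P)\to\cG(P)$ is a Segal equivalence.
\end{lemma}

\begin{proof}
We impose the bound in one direction at a time. By Observation~\ref{obs.rigid}(2), we may fix the indices in the other directions. This leaves a simplicial space $A$, with $A(q)$ open in $T\times\{c_0\leq\dots\leq c_q\}$. Here $T$ records $e$ and the other cuts, subject to the bounds already imposed. We must show that the part $A^\lambda$ where $c_q-c_0<\lambda$ is Segal equivalent to $A$.

Let $(t;a\leq b)\in A(1)$. The other cuts meet the strata in finitely many manifolds near the box. By Sard's theorem on these manifolds, the $c$ with $(t;c)\in A(0)$ are dense in $[a,b]$. By the definition of transversality, every weakly increasing sequence of such $c$ is a simplex of $A$.

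For $O\subset\RR$, let $N(O)$ be the simplicial space of weakly increasing sequences in $O$. Consider the poset, under inclusion, of pairs $(V,O)$ such that:
\begin{itemize}
\item $V\subset T$ is open;
\item $O$ is a nonempty finite union of bounded open intervals, with gaps shorter than $\lambda$;
\item $V\times N(O)\subset A$.
\end{itemize}
By the preceding paragraph and openness, each simplex $(t;c)$ of $A$ lies in some $V\times N(O)$.

Suppose it lies in finitely many, indexed by $(V_j,O_j)$. Let $V_0=\bigcap V_j$, and let $J$ be the intersection of the convex hulls of the $O_j$. Then
\[
(V_j,O_j)\ \geq\ (V_0,O_j\cap J)\ \leq\ \bigl(V_0,\textstyle\bigcup_iO_i\cap J\bigr)
\]
is a zigzag among pairs containing $(t;c)$, and it is monotone in $(V_j,O_j)$. So the subposet of pairs containing $(t;c)$ is weakly contractible. By the Seifert--van Kampen theorem, $A^\lambda\to A$ is the colimit of the maps $V\times N(O)^\lambda\to V\times N(O)$.

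Let $J_0<\dots<J_r$ be the components of $O$. By convexity, $N(O)\simeq\Delta^r$. Likewise $N(O)^\lambda$ is equivalent to the union of those faces $\Delta^{\{a,\dots,b\}}$ for which $J_a$ and $J_b$ are at distance less than $\lambda$. This union contains the spine, so its inclusion is a Segal equivalence by \cite[Lemma 10.1]{Re}.
\end{proof}

\begin{prop}\label{prop.descent}
Let $\{P_\alpha\}$ be an open cover of a pattern $P$. The map
\[
\colim\ \cG(P_{\alpha_0}\cap\dots\cap P_{\alpha_r})\longrightarrow\cG(P),
\]
with colimit over nonempty finite sets of indices, is a Segal equivalence.
\end{prop}

\begin{proof}
Let $P^\lambda\subset P$ be the open set of those $(e,w)$ for which some $P_\alpha$ contains $\{e\}\times(w+[-\lambda,\lambda]^N)$. These sets increase to $P$ as $\lambda\to0$. Since boxes are compact, $\cG$ carries increasing unions to colimits. So it suffices to treat the cover of $P^\lambda$ by the sets $P_\alpha\cap P^\lambda$.

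By Lemma~\ref{lem.small}, we may replace $\cG$ by $\cG^\lambda$ throughout. The spaces $\cG^\lambda(P_\alpha\cap P^\lambda)$ form a levelwise open cover of $\cG^\lambda(P^\lambda)$, so the resulting map is a levelwise equivalence.
\end{proof}

\subsection{The invariance theorem}

\begin{theorem}\label{thm.inv}
\begin{enumerate}
\item[(A)] Let $P$ be a pattern of depth at most $m$, where $m\geq1$, and put $S=S_m$. Let $D$ be rigid, and fix a map $\zeta\colon\cG(P\smallsetminus S)\to D$. There is a local system $\cL$ on $S$ with the following property. For each map of patterns $P'\to P$, with $S'$ the preimage of $S$, the space of extensions of $\zeta|\cG(P'\smallsetminus S')$ over $\cG(P')$ is naturally equivalent to $\Gamma(S';\cL)$.
\item[(B)] A map of patterns that is a weak equivalence on every stratum induces a rigid equivalence on $\cG$.
\end{enumerate}
\end{theorem}

We argue by induction on $N$, and for fixed $N$ by induction on the depth. Statement (B) holds in depth $0$, where $\cG(P)\simeq P$; this includes the case $N=0$. \emph{For the rest of this section, fix $N\geq m\geq1$. Assume (B) for all patterns on $\RR^{N-1}$, and for patterns on $\RR^N$ of depth less than $m$.}

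\subsection{Graphs}

Write $\RR^N=\RR^m\times\RR^l$, with coordinates $(x,y)$. Fix a nonempty model $Z\subset\RR^m$. An open set $Y\subset E\times\RR^l$ and a smooth map $\varphi\colon Y\to\RR^m$ determine the \emph{graph pattern}
\[
P_\varphi=\RR^m\times Y,\qquad d=d_Z\bigl(x-\varphi(e,y)\bigr).
\]
Its deepest stratum $S$ is the graph of $\varphi$.

Let $K_Z$ and $\partial K_Z$ be the values of $\cG$ on the patterns $(\RR^m,d_Z)$ and $(\RR^m\smallsetminus0,d_Z)$. We regard them as constant in the last $l$ directions. Translating the $x$-cuts by $\varphi$ identifies the slice of $\cG(P_\varphi)$ where all $y$-indices vanish with $Y\times K_Z$. The degeneracies then give natural maps
\begin{equation}\label{eq.graph}
Y\times K_Z\longrightarrow\cG(P_\varphi),\qquad Y\times\partial K_Z\longrightarrow\cG(P_\varphi\smallsetminus S).
\end{equation}

Write $x=(x_1,x')$ and $\varphi=(\varphi_1,\varphi')$, and put $z'=x'-\varphi'(e,y)$.

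\begin{lemma}\label{lem.slice}
Fix the index $p$ in the direction $x_1$. The resulting slice of $\cG(P_\varphi)$ is naturally equivalent to $\cG(P^p)$ for a pattern $P^p$ on $\RR^{N-1}$, with parameters $(e,\,c_0<\dots<c_p)$. In the coordinates $(e,c,y,z')$, the set $P^p$ and its depth function do not depend on $\varphi'$.
\end{lemma}

\begin{proof}
Restricting to strictly increasing $x_1$-cuts does not change the weak homotopy type. Indeed, on a compact family the perturbation $c_a\mapsto c_a+\epsilon a$ preserves transversality for small $\epsilon$.

For $\sigma\in\{-1,0,1\}$, let $Z^\sigma=\{z'\mid(\sigma,z')\in Z\}$. These are models, and $Z^{\pm1}\subset Z^0$ because $Z$ is closed. Call $(e,c,y,z')$ a \emph{wall point} if $z'\in Z^0$ and $\varphi_1(e,y)=c_a$ for some $a$. Let $P^p$ be the complement of the closed set of wall points at which $d\varphi_1=0$. Define the depth to be
\begin{itemize}
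\item $1+\nu(z')$ at wall points;
\item $\nu(z')$ at other points for which $(x_1-\varphi_1,z')\in Z$ for some $x_1\in[c_0,c_p]$;
\item $0$ elsewhere.
\end{itemize}
Near a wall point, this function is pulled back from a model along the submersion $(\varphi_1-c_a,z')$. Near any other point, it vanishes or is pulled back along $z'$ from some $Z^\sigma$. So $P^p$ is a pattern.

It remains to compare transversality. Let $g'$ be a grid in $\RR^{N-1}$. Take $w\in|g'|$ and $x_1\in[c_0,c_p]$ with $(x_1-\varphi_1,z')\in Z$. Let $M\subset\RR^{N-1}$ be the submanifold cut out by those components of $z'$ that vanish at $w$. The stratum through $(x_1,w)$ is locally either $\RR\times M$ or the graph of $\varphi_1$ over $M$.

Unless $x_1=\varphi_1$ is a cut, transversality at $(x_1,w)$ says that the coordinates indexed by $I_{g'}(w)$ are submersive on $M$. If $x_1=\varphi_1=c_a$, it says that $d\varphi_1\neq0$ and that those coordinates are submersive on $M\cap\{\varphi_1=c_a\}$. The second condition implies the first. Taken over all $x_1$, these are exactly the conditions for $g'$ to be transverse to $P^p$ at $w$.
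\end{proof}

\begin{prop}\label{prop.graph}
Both maps in \eqref{eq.graph} are rigid equivalences.
\end{prop}

\begin{proof}
If $\varphi=0$, both maps are levelwise equivalences, as one sees by shrinking the $y$-cuts to their first corner.

A deformation of $\varphi$ is a graph pattern on $Y\times[0,1]$, with parameters $E\times[0,1]$. If the inclusions of its two ends induce rigid equivalences on $\cG$, then the assertion for one end is equivalent to the assertion for the other.

For the second map, use the deformation $t\varphi$. In the coordinate $x-t\varphi$, each stratum is a product with $[0,1]$. After removing $S$ the depth is less than $m$, so (B) applies. This reduces the assertion to $\varphi=0$.

We turn to the first map.

\emph{The case $m\geq2$.} Use the deformation $(\varphi_1,t\varphi')$. By Lemma~\ref{lem.slice}, each slice in the direction $x_1$ is given by a pattern on $\RR^{N-1}$ whose strata are products with $[0,1]$. By (B) for $\RR^{N-1}$ and Observation~\ref{obs.rigid}(2), both ends induce rigid equivalences. So we may assume $\varphi'=0$. Slicing in the direction $x_2$ instead, we deform $\varphi_1$ to $0$ in the same way.

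\emph{The case $m=1$, with $d\varphi$ nowhere zero.} Here $K_Z\simeq\Delta^1$. Each stratum of $P^p$ is a disjoint union of sets on which $\varphi$ has a prescribed position among the cuts. Translating the cuts by $\varphi$ identifies each such set with the product of $Y$ and a nonempty convex set. By (B) for $\RR^{N-1}$, a map between graph patterns of this kind therefore induces a rigid equivalence whenever it is a weak equivalence on $Y$. We use this to simplify $(Y,\varphi)$.

Both sides of \eqref{eq.graph} satisfy descent in $Y$. So we may assume that $\epsilon\,\partial\varphi/\partial y_i>0$ on $Y$, for some $i$ and some sign $\epsilon$. This condition is convex, so linear interpolation reduces us to $\varphi=\epsilon y_i$.

Now take $Y$ itself as a space of parameters, and put
\[
\widetilde Y=\bigl\{((e,y_0),y)\in Y\times\RR^l\ \big|\ \{e\}\times[y_0,y]\subset Y\bigr\}.
\]
The map $\widetilde Y\to Y$ that forgets $y_0$ and the inclusion $\widetilde Y\subset Y\times\RR^l$ are homotopy equivalences. Both are compatible with $\varphi=\epsilon y_i$. So we are reduced to the single hyperplane $x=\epsilon y_i$ in $\RR^N$, multiplied by a space of parameters.

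A grid is transverse to this hyperplane exactly when $c_a\neq\epsilon b_j$ for all $x$-cuts $c_a$ and all $y_i$-cuts $b_j$. The components of the space of such grids are convex, and are indexed by the signs of the numbers $c_a-\epsilon b_j$. For $\epsilon=-1$, these systems of signs are the monotone maps $[p]\times[q]\to[1]$. So the first map in \eqref{eq.graph} is $\Delta^1\to Q$, extended constantly in the other directions. For $\epsilon=1$ it is the vertical reversal of this map. Both are rigid equivalences by Observation~\ref{obs.rigid}(3).

\emph{The general case $m=1$.} Let $Y^{\reg}\subset Y$ be the open set where $d\varphi\neq0$. Inside $\cG(P_\varphi)$, let $\cG^{\reg}$ consist of the grids whose $y$-box lies in $Y^{\reg}$. Let $\cG^{\off}$ consist of the grids for which $\varphi$ avoids every $x$-cut on the $y$-box.

The pattern $P^p$ is the union of the open sets $\{d\varphi\neq0\}$ and $\{\varphi\neq c_0,\dots,c_p\}$. Applying Proposition~\ref{prop.descent} to each slice, we see that
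\[
\cG^{\off}\amalg_{\cG^{\off}\cap\cG^{\reg}}\cG^{\reg}\longrightarrow\cG(P_\varphi)
\]
is a Segal equivalence. Shrinking the $y$-cuts gives levelwise equivalences
\[
Y\times K_Z\simeq\cG^{\off},\qquad Y^{\reg}\times K_Z\simeq\cG^{\off}\cap\cG^{\reg}.
\]
So, up to Segal equivalence, $Y\times K_Z\to\cG(P_\varphi)$ is a cobase change of $Y^{\reg}\times K_Z\to\cG^{\reg}$. The latter is a rigid equivalence by the preceding case.
\end{proof}

\subsection{Straightening near the deepest stratum}

Let $P$, $S$, $D$, and $\zeta$ be as in Theorem~\ref{thm.inv}(A). For a map $E'\to E$, write $P_{E'}$ and $S_{E'}$ for the pullbacks. For an open subset $S'\subset S_{E'}$, let $\Ext(S')$ be the space of extensions of $\zeta$ from $\cG(P_{E'}\smallsetminus S_{E'})$ to $\cG\bigl(S'\cup(P_{E'}\smallsetminus S_{E'})\bigr)$.

Proposition~\ref{prop.descent} has two consequences. First, $\Ext$ is a sheaf in $S'$. Second, for any open $P'\subset P_{E'}$ with $P'\cap S_{E'}=S'$, the space $\Ext(S')$ is the space of extensions of $\zeta$ from $\cG(P'\smallsetminus S')$ to $\cG(P')$.

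\begin{prop}\label{prop.local}
Each point of $S$ has an open neighborhood $U\subset S$, carrying a local system $\cL_U$, such that $\Ext(S')\simeq\Gamma(S';\cL_U)$ naturally in $S'$ over $U$.
\end{prop}

\begin{proof}
Near the given point, write $d=d_Z\circ f$, where $f$ takes values in $\RR^m$ and $S=\{f=0\}$. After permuting coordinates, write $w=(x,y)\in\RR^m\times\RR^l$ so that the value $M$ of $\partial f/\partial x$ at the point is invertible. Changing the sign of one component of $f$, and changing $Z$ accordingly, we may assume $\det M>0$. Locally $S$ is a graph $x=\varphi(e,y)$.

Interpolate linearly from $f$ to $M(x-\varphi)$, and then follow a path from $M$ to the identity matrix. This gives a smooth family $f^s$, for $s\in\RR$, with
\[
f^s=f\ \text{ for }s\leq0,\qquad f^s=x-\varphi\ \text{ for }s\geq1.
\]
Each $f^s$ vanishes on $S$, and $\partial f^s/\partial x$ is invertible at the point. By the inverse function theorem, there are an open set $Y\subset E\times\RR^l$, an open ball $B\subset\RR^m$, and an open cube $O$ centered at $0$ with the following property. The set $B\times Y$ is a neighborhood of the point, and for all $s$ and all $(e,y)\in Y$ the map $f^s(e,-,y)$ carries $B$ diffeomorphically onto a set containing $O$.

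Define the \emph{tubes}
\[
T_s=\{(e,x,y)\in B\times Y\mid f^s\in O\}\ \cong\ Y\times O,
\]
with depth $d_Z\circ f^s$. Then $T_0$ is open in $P$, and $T_1$ is open in $P_\varphi$. Put $U=S\cap T_0\cong Y$. In each of the patterns below, $S$ denotes the deepest stratum.

To compare $T_0$ with $T_1$, we let $s$ vary with position. Take $E\times C^\infty(\RR^N)$ as the space of parameters. Let $\wT$ be the open set of those $(e,u,w)$ such that, for $s=u(w)$,
\begin{equation}\label{eq.ineq}
(e,w)\in T_s\qquad\text{and}\qquad\|\partial_sf^s\|\,\|du\|<\mu(df^s)\ \text{ at }(e,w).
\end{equation}
Here $\mu$ is the least singular value. The function $F(e,u,w)=f^{u(w)}(e,w)$ has differential
\[
dF=df^s+\partial_sf^s\otimes du,
\]
so it is a submersion on $\wT$. Give $\wT$ the depth $d_Z\circ F$. The constant functions $u=-1$ and $u=2$ define maps of patterns $T_0\to\wT\leftarrow T_1$. We show that they induce rigid equivalences, both with and without $S$. We treat $T_0$; the case of $T_1$ is symmetric.

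\emph{Step 1: the complement of $S$.} Deform $(e,u,w)$ by moving $u$ linearly to the constant function with value $u(w)$. This preserves \eqref{eq.ineq} and the value of $F$. It retracts $\wT$, stratum by stratum, onto $\{(s,e,w)\mid(e,w)\in T_s\}\cong\RR\times Y\times O$. So $T_0\to\wT$ is an equivalence on each stratum. By (B) in depth less than $m$, the map $\cG(T_0\smallsetminus S)\to\cG(\wT\smallsetminus S)$ is a rigid equivalence.

\emph{Step 2: a pushout.} Let $\wT_-\subset\wT$ be the open set where $u(w)<0$, and put $\wT'=\wT_-\cup(\wT\smallsetminus S)$. On $\wT_-$ we have $F=f$. Moving $u$ linearly to $-1$ gives levelwise equivalences $\cG(T_0)\simeq\cG(\wT_-)$ and $\cG(T_0\smallsetminus S)\simeq\cG(\wT_-\smallsetminus S)$. By descent,
\[
\cG(T_0)\amalg_{\cG(T_0\smallsetminus S)}\cG(\wT\smallsetminus S)\longrightarrow\cG(\wT')
\]
is a Segal equivalence. With Step 1, this shows that $\cG(T_0)\to\cG(\wT')$ is a rigid equivalence.

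\emph{Step 3: $\cG(\wT')\to\cG(\wT)$ is a levelwise equivalence.} The subspace $\cG(\wT')(p)$ consists of those $(e,u,g)$ with $u<0$ on $S\cap|g|$. Let $(e_\kappa,u_\kappa,g_\kappa)$ be a family in $\cG(\wT)(p)$ indexed by a disk. It suffices to deform this family into the subspace by decreasing $u$, since such a deformation preserves the subspace.

The set $L=\{(\kappa,w)\mid w\in|g_\kappa|\}$ is compact. Choose $C>0$ exceeding $u_\kappa(w)$ on $L$. For $\delta>0$, choose a smooth function $\chi\colon[0,\infty)\to[0,1]$ that equals $1$ near $0$, has compact support in $[0,\delta)$, and satisfies $r|\chi'(r)|\leq\delta$. Such a function exists because $\int_0^\delta dr/r$ diverges. Put
\[
u^t_\kappa=u_\kappa-tC\,\chi\bigl(|f(e_\kappa,-)|\bigr),\qquad 0\leq t\leq1,
\]
near $L$. We extend this to all of $\RR^N$ by multiplying the last term by a bump function equal to $1$ near $L$. At $t=1$ the function is negative on $S\cap L$. It remains to check that the deformation stays in $\cG(\wT)$ when $\delta$ is small.

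Near points of $L$ where $|f|\geq\delta$, nothing changes. The other points of $L$ approach the compact set $S\cap L$ as $\delta\to0$. Since $\partial_sf^s$ vanishes on $S$, we have $\|\partial_sf^s\|=O(|f|)$ there, uniformly in $s$. Hence
\[
\|\partial_sf^s\|\,\|du^t\|=O(|f|)\cdot O\bigl(1+|\chi'(|f|)|\bigr)=O(\delta).
\]
For small $\delta$, condition \eqref{eq.ineq} therefore holds at these points, and $dF=df^s+O(\delta)$.

For a set $I$ of directions, let $L_I\subset L$ be the compact set where $I\subset I_{g_\kappa}(w)$. The original grids are transverse to $S$, and $\ker df^s$ is the tangent space of $S$. So $(df^s,dw_I)$ is surjective on $S\cap L_I$ for every $s$. By compactness, for small $\delta$ the map $(dF,dw_I)$ is surjective at all points of $L_I$ with $|f|<\delta$, throughout the deformation. This gives transversality to every stratum, and completes Step 3.

\emph{Conclusion.} The map $T_1\smallsetminus S\to P_\varphi\smallsetminus S$ is the inclusion $Y\times(O\smallsetminus0)\subset Y\times(\RR^m\smallsetminus0)$. It is an equivalence on strata, so it induces a rigid equivalence by (B) in depth less than $m$. By descent for $P_\varphi=T_1\cup(P_\varphi\smallsetminus S)$, so does $T_1\to P_\varphi$. Together with Proposition~\ref{prop.graph}, we have rigid equivalences
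\[
\cG(T_0)\to\cG(\wT)\leftarrow\cG(T_1)\to\cG(P_\varphi)\leftarrow Y\times K_Z.
\]
They are compatible with rigid equivalences from $\cG(T_0\smallsetminus S)$ to $Y\times\partial K_Z$.

Thus $\zeta$ determines a map $Y\to\Map(\partial K_Z,D)$. Let $\cL_U$ be the pullback of $\Map(K_Z,D)\to\Map(\partial K_Z,D)$ along it. Any $S'$ over $U$ projects homeomorphically onto an open subset $Y'$ of the pullback of $Y$ along $E'\to E$. The constructions above are natural in $Y'$, and the same arguments apply to it. They identify $\Ext(S')$ with $\Gamma(Y';\cL_U)$.
\end{proof}

\subsection{Proof of the invariance theorem}

\begin{proof}[Proof of Theorem~\ref{thm.inv}]
Cover $S$ by sets $U$ as in Proposition~\ref{prop.local}. Call a singular simplex of $S$ \emph{small} if it lies in one of them. For a small simplex $\sigma\colon t\mapsto(e_t,w_t)$, with domain $\Delta^q$, put
\[
S(\sigma,\epsilon)=\{(t,w)\mid(e_t,w)\in S,\ |w-w_t|<\epsilon\},\qquad
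\cL(\sigma)=\colim_{\epsilon\to0}\Ext\bigl(S(\sigma,\epsilon)\bigr).
\]
Here $S(\sigma,\epsilon)$ is an open subset of the pullback of $S$ along $\Delta^q\to E$. The space $\cL(\sigma)$ is functorial in $\sigma$.

Suppose $\sigma$ lies in $U$. For small $\epsilon$, the sets $S(\sigma,\epsilon)$ lie over $U$. They are interleaved with the sets $\{|y-y_t|<\epsilon'\}$, each of which is the product of $\Delta^q$ and a ball. So $\cL(\sigma)\simeq\Gamma(\Delta^q;\cL_U)$. It follows that $\cL$ inverts all simplicial operators. Since the small simplices have the weak homotopy type of $S$, the functor $\cL$ is a local system on $S$.

For any $S'$, restrict to the simplices of $S'$ with small image in $S$. This gives a natural map $\Ext(S')\to\Gamma(S';\cL)$. It is a map of sheaves on $S'$, and it is an equivalence on every open subset lying over some $U$. So it is an equivalence. This proves (A).

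Now let $P'\to P$ be a weak equivalence on strata, between patterns of depth at most $m$. Factor the induced map as
\[
\cG(P')\longrightarrow\cG(P')\amalg_{\cG(P'\smallsetminus S')}\cG(P\smallsetminus S)\longrightarrow\cG(P).
\]
The first map is a rigid equivalence by (B) in depth less than $m$. The second is a rigid equivalence by (A), since $\Gamma(S;\cL)\simeq\Gamma(S';\cL)$ for every $D$ and $\zeta$. This proves (B) in depth $m$. The depth never exceeds $N$, so the induction is complete.
\end{proof}

\section{The tangle hypothesis}

Fix $n\geq0$ and $k\geq1$, and put $N=n+k$. In this section, we exhibit the space of all tangles as a pattern. We then compare its $N$-uple space with the globular category of tangles, and apply Theorem~\ref{thm.inv}.

\subsection{The category of tangles}

A \emph{tangential structure} is a Hurewicz fibration $\theta\colon B\to\Gr_n(\RR^N)$. Let $\Psi^\theta$ be the space of pairs $(W,\ell)$, where $W\subset\RR^N$ is a smooth $n$-dimensional submanifold without boundary that is closed as a subset, and $\ell\colon W\to B$ lifts its Gauss map. We use the topology of Galatius--Randal-Williams \cite{GRW}. In it, $(W',\ell')$ is near $(W,\ell)$ if, on a large compact set, $W'$ is the graph of a $C^\infty$-small normal field on $W$ and $\ell'$ is near $\ell$.

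The structure $\fr$ is the path fibration at the plane $V_0=\{0\}\times\RR^n$. So a framing is a nullhomotopy of the Gauss map, as in \cite[\S4.4]{Lu1}.

Let $P^\theta=\Psi^\theta\times\RR^N$. Give $(W,\ell,w)$ depth $k$ if $w\in W$, and depth $0$ otherwise. Nearby submanifolds are locally graphs, so this is a pattern, with model $\{0\}\subset\RR^k$. Then $X^\theta:=\cG(P^\theta)$ is the usual $N$-uple space of submanifolds with transverse cutting hyperplanes.

\begin{definition}
The flagged $(\infty,N)$-category of \emph{$\theta$-tangles} is
\[
\Tang^\theta_{n\subset n+k}:=\Glob(X^\theta).
\]
It is pointed by the empty tangle.
\end{definition}

We use the standard description of $X^\theta$; see \cite{CS}, \cite{SP2}, and \cite{CHS}. It follows from isotopy extension, with $\ell$ carried along by homotopy lifting. The $N$-uple space $X^\theta$ is Segal. Its value $X^\theta(p)$ is the moduli space of those $(W,\ell)$ that are invariant under translation in each direction $i$, both near the cuts $w_i=0,\dots,p_i$ and outside $0\leq w_i\leq p_i$. Degenerate cells are tangles invariant in the corresponding direction, and restriction to a union of cuts is a fibration. For the agreement of $\Glob$ with the directly globular definition of bordisms, see \cite[Proposition 6.10]{CS}.

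\begin{lemma}\label{lem.strata}
The stratum $S_0$ of $P^\theta$ is contractible. The map $S_k\to B$, given by $(W,\ell,w)\mapsto\ell(w)$, is a homotopy equivalence.
\end{lemma}

\begin{proof}
Dilate $W$ about $w$ by a factor tending to infinity. Dilation preserves tangent planes, so $\ell$ is carried along. If $w\notin W$, the limit is the empty tangle. If $w\in W$, the limit is the affine tangent plane with the constant lift $\ell(w)$. Finally, translate $w$ to the origin.
\end{proof}

\subsection{Bending tangles}

\begin{prop}\label{prop.glob}
The map $\Tang^\theta_{n\subset n+k}\to X^\theta$ is a rigid equivalence, and $\Tang^\theta_{n\subset n+k}$ has adjoints.
\end{prop}

\begin{proof}
Fix $i<j$. Let $Y$ be the result of applying to $X^\theta$ those $H_{ab}$ with $(a,b)$ preceding $(i,j)$. Then $Y(p)$ is the moduli space of tangles as above whose cuts in direction $a$ are invariant in direction $b$, for all these pairs $(a,b)$.

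This description follows by induction on $(i,j)$. The pullback defining $H_{ij}$ may be formed over the space of cuts in the directions $a<i$, which does not depend on $p_i$ or $p_j$. Over that space, restriction to the cuts in direction $i$ is a fibration. So the pullback is computed by imposing invariance strictly.

By Lemma~\ref{lem.comp} and Observation~\ref{obs.rigid}(2), it suffices to find companions for the vertical arrows in each $(i,j)$-slice of $Y$. Such an arrow $v$ is a tangle that is invariant in direction $i$. It is also invariant in direction $j$ outside a compact subinterval of $0<w_j<1$. So it is the preimage of a tangle $W_0\subset\RR^{N-1}$ under the map that replaces $(w_i,w_j)$ by $w_j$.

Let $\beta(w_i,w_j)$ be a smooth function whose two partial derivatives are nonnegative and never both zero. Let $v_\beta$ be the preimage of $W_0$ under the map that replaces $(w_i,w_j)$ by $\beta(w_i,w_j)$. The segment from $dw_j$ to $d\beta$ determines, at each point of $v_\beta$, a path from a tangent plane of $v$ to the tangent plane of $v_\beta$. We transport $\ell$ along it. For this we use a lifting function for $\theta$ that is stationary on constant paths, which exists because the Grassmannian is metrizable.

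This construction is continuous in $\beta$. It changes nothing where $v$ is invariant in direction $j$, in particular on the cuts in directions $a<i$. It also preserves invariance in directions other than $i$ and $j$. Since $v$ is invariant in each direction $b$ with $i<b<j$, the tangle $v_\beta$ satisfies all the invariance conditions defining $Y$.

Put $h=v_{w_i}$. Take for $\beta$ the functions $\min(w_i,w_j)$ and $\max(w_i,w_j)$, smoothed in a narrow band about the diagonal. This gives two squares, with $v$ and $h$ as target edges and as source edges, respectively. Their other edges are identities. Their vertical and horizontal composites are again of the form $v_\beta$, on a rectangle. Interpolating $\beta$ linearly to $w_j$, or to $w_i$, deforms these composites to the identity squares of $v$ and of $h$. On the boundary, this interpolation gives the unit identifications. So $h$ is a companion of $v$, which proves the first assertion.

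Now let $j=i+1$. The conditions defining $Y$ are then symmetric in the two directions. So the construction also applies after exchanging them or reflecting either one. Every horizontal arrow is therefore a companion of a vertical arrow and a conjoint of a vertical arrow, and every vertical arrow has both a companion and a conjoint. Hence every horizontal arrow has both adjoints. With indices $1$ in the earlier directions and $0$ in the later ones, these arrows are the $i$-morphisms of $\Tang^\theta_{n\subset n+k}$.
\end{proof}

\subsection{Proof of the tangle hypothesis}

\begin{proof}[Proof of Theorem~\ref{thm.tang}]
Put $D=\Sq^N(\cC)$. By Proposition~\ref{prop.cubes}, $D$ is rigid and $\Glob(D)\simeq\cC$. With Proposition~\ref{prop.glob}, this gives
\[
\Map_\ast(\Tang^\theta_{n\subset n+k},\cC)\ \simeq\ \Map_\ast(\Tang^\theta_{n\subset n+k},D)\ \simeq\ \Map_\ast(X^\theta,D).
\]
By Lemma~\ref{lem.strata}, $\cG(S_0)\simeq S_0$ is contractible. So the last space is the space of extensions over $\cG(P^\theta)$ of the constant map $\zeta\colon\cG(S_0)\to D$ at $\uno$.

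Apply Theorem~\ref{thm.inv}(A) to the pattern $P^{\sf id}$ associated with the identity of $\Gr_n(\RR^N)$. We obtain a local system $\cE_\cC$ on its deepest stratum, which is equivalent to $\Gr_n(\RR^N)$. For the map $P^\theta\to P^{\sf id}$, the theorem and Lemma~\ref{lem.strata} give a natural equivalence
\[
\Map_\ast(\Tang^\theta_{n\subset n+k},\cC)\ \simeq\ \Gamma(B;\theta^\ast\cE_\cC).
\]

To identify the fiber, let $P_0=\RR^N$ be the pattern given by the single plane $V_0$. With the constant framing, it maps to $P^{\fr}$. The deepest strata of $P_0$ and $P^{\fr}$ are both contractible. So Theorem~\ref{thm.inv}(A) shows that restriction is an equivalence
\[
\Map_\ast(X^{\fr},D)\xrightarrow{\ \simeq\ }\Map_\ast(K,D),\qquad K:=\cG(P_0)/\cG(P_0\smallsetminus V_0),
\]
and that both sides are the fiber of $\cE_\cC$ at $V_0$.

A grid transverse to $V_0$ either has a box disjoint from $V_0$, or has $0$ strictly between two consecutive cuts in each of the first $k$ directions. The grids of the second kind form convex components, indexed by $\prod_{i\leq k}\{1,\dots,p_i\}$. Thus $K$ is the external smash product of $k$ copies of $\Delta^1/\partial\Delta^1$, constant in the last $n$ directions. This object is globular, so
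\[
\Map_\ast(K,D)\ \simeq\ \Map_\ast(K,\cC)\ \simeq\ \kEnd_\cC(\uno).
\]
The generating cell of $K$ is the tangle $\{0\}\subset\RR^k$. So the composite equivalence is evaluation at that tangle.
\end{proof}

For $j<k$, the space of $j$-morphisms of $\Tang^\theta_{n\subset n+k}$ is contractible, since only the empty tangle occurs. So the tangle category is the deloop of the $\mathcal E_k$-monoidal flagged $(\infty,n)$-category $\Omega^k\Tang^\theta_{n\subset n+k}$. Let $\fX$ be an $\mathcal E_k$-monoidal $(\infty,n)$-category with duals and adjoints; this means that $\fB^k\fX$ has adjoints. Then
\begin{equation}\label{eq.ek}
\Map_{\mathcal E_k}(\Omega^k\Tang^\theta_{n\subset n+k},\fX)\ \simeq\ \Map_\ast(\Tang^\theta_{n\subset n+k},\fB^k\fX)\ \simeq\ \Gamma(B;\theta^\ast\cE_{\fB^k\fX}).
\end{equation}
For $\theta=\fr$, this space is $\obj(\fX)$. This is the form in which Baez and Dolan stated the hypothesis.

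\section{The cobordism hypothesis}

The passage to infinite codimension follows \cite[\S4]{AF1}.

\subsection{Construction of $\Bord_n^\theta$}

Write $\Gr^k=\Gr_n(\RR^k\times\RR^n)$. Include $\Gr^k$ in $\Gr^{k+1}$ by adding a first coordinate equal to zero, so that the colimit is $\mathsf{BO}(n)$. Let $\theta_k\colon B_k\to\Gr^k$ be a compatible sequence of tangential structures, with colimit $\theta\colon B\to\mathsf{BO}(n)$. The path fibrations give such a sequence, with $B$ contractible. So do the restrictions of any fibration over $\mathsf{BO}(n)$.

Send $W$ to $\{0\}\times W$, and add the cuts $-1\leq1$ in the new direction. The two new faces miss the tangle, so they lie in the contractible object $\cG(S_0)$. We obtain pointed maps
\[
\Tang^{\theta_k}_{n\subset n+k}\longrightarrow\Omega\,\Tang^{\theta_{k+1}}_{n\subset n+k+1}.
\]
In the framed case, they carry the generating point to the generating point.

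\begin{definition}
The symmetric monoidal flagged $(\infty,n)$-category of \emph{$\theta$-bordisms} is
\[
\Bord_n^\theta:=\colim_k\ \Omega^k\Tang^{\theta_k}_{n\subset n+k}.
\]
\end{definition}

\subsection{Proof of the cobordism hypothesis}

\begin{proof}[Proof of Theorem~\ref{thm.bord}]
Symmetric monoidal structures are the limit of $\mathcal E_j$-monoidal structures, and the forgetful functors among them preserve sequential colimits. So $\Map^\otimes(\Bord_n^\theta,\fX)$ is the limit over $j\leq k$ of the spaces $\Map_{\mathcal E_j}(\Omega^k\Tang^{\theta_k}_{n\subset n+k},\fX)$. Restricting to the diagonal and using \eqref{eq.ek}, we get
\[
\Map^\otimes(\Bord_n^\theta,\fX)\ \simeq\ \lim_k\ \Gamma(B_k;\theta_k^\ast\cE_{\fB^k\fX}).
\]
In the framed case, evaluation at the point identifies this tower with the constant tower at $\obj(\fX)$. This proves the first assertion.

The maps in the tower are natural in the tangential structures. So they are induced by maps of local systems $\cE_{\fB^{k+1}\fX}|_{\Gr^k}\to\cE_{\fB^k\fX}$. By the framed case, these are equivalences at $V_0$. They are therefore equivalences everywhere, because $\Gr^k$ is connected.

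The local systems thus assemble into a local system $\cE$ on $\mathsf{BO}(n)$ with fiber $\obj(\fX)$. This is an action of $\mathsf O(n)$ on $\obj(\fX)$. The limit above is $\Gamma(B;\theta^\ast\cE)\simeq\Map^{\mathsf O(n)}(F,\obj(\fX))$.
\end{proof}

\section{Enrichments}

The main theorems of \cite{AF1} are stated for higher categories of functors, rather than for spaces of functors. Those forms follow from ours.

The category $\Fun_\ast(\Tang^\theta_{n\subset n+k},\cC)$ is the fiber over $\uno$ of the functor
\[
\Fun(\Tang^\theta_{n\subset n+k},\cC)\longrightarrow\cC
\]
that evaluates at the empty tangle. A cell of a functor category is invertible as soon as its components at objects are invertible, and the tangle category has only one object. So this fiber is an $\infty$-groupoid, namely the space computed in Theorem~\ref{thm.tang}.

In \cite[\S5.2]{AF1}, $\Fun^\otimes(\Bord_n^{\fr},\fX)$ is defined as a limit of categories of pointed functors between deloops. These are $\infty$-groupoids for the same reason. We conclude that, with no further assumption,
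\[
\Fun_\ast(\Tang^{\fr}_{n\subset n+k},\cC)\simeq\kEnd_\cC(\uno)
\qquad\text{and}\qquad
\Fun^\otimes(\Bord_n^{\fr},\fX)\simeq\obj(\fX).
\]

\end{document}
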